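\documentclass[12pt]{amsart}
\usepackage[margin=23mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wt}{\mathsf{w}}

\title{Small nodal sets of Steklov eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We disprove the lower bounds in the Steklov analogue of Yau's conjecture on smooth strictly convex domains in $\mR^d$, and we find the correct exponents.
\end{abstract}
\maketitle

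\section{Introduction}
The Steklov problem on a bounded smooth domain $D\subset\mR^d$ asks for $\lambda\ge0$ and a real function $u\not\equiv0$ such that
\[
\Delta u=0\ \text{ in } D,\qquad \partial_\nu u=\lambda u\ \text{ on }\partial D,
\]
where $\nu$ is the outward normal. Let $g$ be the boundary values of $u$, and let $Z(u)\subset D$ and $Z(g)\subset\partial D$ be the zero sets. The Steklov analogue of Yau's conjecture, see Girouard and Polterovich \cite[Open Problem 11]{GP}, states that for large $\lambda$,
\begin{equation}\label{eq:conj}
\cH^{d-1}(Z(u))\approx\lambda\qquad\text{and}\qquad \cH^{d-2}(Z(g))\approx\lambda .
\end{equation}
Here $\cH^s$ is the Hausdorff measure. For Laplace eigenfunctions, Logunov \cite{Log} proved the corresponding lower bound on every smooth closed manifold. We show that both lower bounds in \eqref{eq:conj} are false. Namely, for $d\ge3$ and any function $\omega(\lambda)\to\infty$ we construct a smooth strictly convex domain, arbitrarily close to the ball, such that along a sequence of eigenfunctions,
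\begin{equation}\label{eq:main}
\cH^{d-1}(Z(u))\le \cH^{d-1}(\partial D)+o(1),\qquad
\cH^{d-2}(Z(g))\le\omega(\lambda)\,\lambda^{\frac{4-d}2}(\log\lambda)^{\frac{d-2}2}.
\end{equation}
Thus the interior nodal measure stays bounded, and for $d\ge5$ the boundary nodal measure tends to zero. The sets $Z(g)$ shrink to a circle. This also answers in the negative the question whether they are dense at the scale $1/\lambda$ \cite[Open Problem 10(ii)]{GP}. The precise statement is Theorem~\ref{th:main}.

The study of \eqref{eq:conj} began with Bellov\'a and Lin \cite{BL}. In the real-analytic case the upper bounds were proved by Zelditch \cite{Zel} on the boundary and by Zhu \cite{Zhu} in the interior. Polterovich, Sher, and Toth \cite{PST} obtained the two-sided interior estimate on real-analytic surfaces. In the smooth case, the best lower bounds known to us are
\begin{equation}\label{eq:known}
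\cH^{d-1}(Z(u))\gtrsim1\qquad\text{and}\qquad \cH^{d-2}(Z(g))\gtrsim\lambda^{\frac{4-d}2}.
\end{equation}
The first is due to Decio \cite{Dec}, who improved on Sogge, Wang, and Zhu \cite{SWZ}. The second was proved by Wang and Zhu \cite{WZ} when $0$ is a regular value of $g$; in Theorem~\ref{th:lower} we obtain it without this assumption. By \eqref{eq:main}, for $d\ge3$ the first bound in \eqref{eq:known} is optimal, and so is the exponent in the second. We do not determine the optimal logarithmic factor on the boundary. Nor do we address the upper bounds in \eqref{eq:conj}, or the lower bounds for real-analytic domains.

Our starting point is the Douglas formula in $L^p$ of Bogdan, Fafu{\l}a, and Rutkowski \cite{BFR}. It expresses the energy of a harmonic function by the jumps of its boundary values, weighted by the Feller kernel $\gamma_D$, the normal derivative of the Poisson kernel. The endpoint $p=1$ of the formula gives Theorem~\ref{th:lower}. The positivity and the slow decay of $\gamma_D$ give the counterexample. Indeed, we start from the harmonic polynomial $\Re(x_1+ix_2)^k$, which concentrates near a great circle. A tiny corrugation of the boundary converts a part of it into a nonnegative bump $b$. Away from the circle, $g$ is then close to a positive multiple of $\int\gamma_D(\cdot,\xi)b(\xi)\,d\xi$, and so it has no zeros there.

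The closest earlier construction is that of Bruno and Galkowski \cite{BG}. They found analytic planar domains where exponentially small low-frequency components of $u$ remove the zeros from a fixed interior disk. We use low-frequency components, too, but ours are only polynomially small and they dominate on almost all of the boundary. The main difficulty is that approximate eigenfunctions need not be close to true ones, cf. Arnol'd \cite{Arn}. We overcome it with a second corrugation, of twice the frequency, borrowing the classical way of opening a spectral gap for Hill's equation.

In the plane the answer is different. For smooth simply connected domains we have $\cH^1(Z(u))/\log\lambda\to\infty$, and the divergence may be arbitrarily slow, see Theorem~\ref{th:plane}. So the lower bound of \cite{PST} does not extend to smooth domains.

The paper proceeds as follows. Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:lower} contains the lower bound. In Section~\ref{sec:constr} we construct the eigenfunctions, and in Section~\ref{sec:nodal} we estimate their nodal sets and prove \eqref{eq:main}. Section~\ref{sec:plane} treats $d=2$.

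\section{Preliminaries}\label{sec:prelim}
All domains are bounded, connected, and of class $C^\infty$. We write $a\lesssim b$ if $a\le Cb$ with a constant $C$, and $a\approx b$ if $a\lesssim b\lesssim a$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\partial D)$.

\subsection{Geometry}
We let $\delta_D(x)=\dist(x,\partial D)$ and $\vec n=-\nu$. We write $x=(y,z)$, where $y=\rho e^{i\theta}\in\mathbb C$ and $z\in\mathbb{R}^{d-2}$. The unit ball is $B$, the unit sphere is $S$, and $\Gamma=\{\rho=1,\ z=0\}$. A function is \emph{even} if it is invariant under $y\mapsto\bar y$. If a function is expanded in $e^{in\theta}$, then the numbers $|n|$ which occur are its \emph{frequencies}. For $h\in C^\infty(S)$ let
\[
D_h=\{r\xi:\ \xi\in S,\ 0\le r<e^{h(\xi)}\}.
\]
We fix $\kappa>0$ such that $\partial D_h$ has positive principal curvatures whenever $\|h\|_{C^2}<\kappa$.

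\begin{definition}
We call $h\in C^\infty(S)$ \emph{admissible} if $h$ is even, $\|h\|_{C^2}<\kappa$, and $h=0$ near $\Gamma$.
\end{definition}

For admissible $h$, the tangent planes at the points of $\Gamma$ show that $\rho<1$ on $\overline{D_h}\setminus\Gamma$.

\subsection{Potential theory}
Let $P_D$ be the Poisson kernel and $P_D[g]$ the Poisson integral. We have
\begin{equation}\label{eq:P}
P_D(x,\xi)\approx\frac{\delta_D(x)}{|x-\xi|^d},\qquad |\nabla_x^jP_D(x,\xi)|\lesssim|x-\xi|^{1-d-j},\qquad j\ge0.
\end{equation}
For the first estimate see \cite[Section 2]{BFR}; the second follows from it by rescaled Schauder estimates. The Dirichlet-to-Neumann operator $\Lambda g=\partial_\nu P_D[g]$ is nonnegative, self-adjoint, and elliptic of order one. It has $O(k^{d-1})$ eigenvalues below $k$, and $\|(1+\Lambda)^sg\|\approx\|g\|_{H^s}$ for $s\in\mathbb N$.

Assume that $D$ is invariant under $y\mapsto\bar y$. Let $0<\sigma\le1$ and $|\lambda_*-\lambda|\le\sigma/2$. For every even $\widetilde u\in C^\infty(\overline D)$ there is a linear combination $u$ of even eigenfunctions with eigenvalues in $[\lambda-\sigma,\lambda+\sigma]$ such that
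\begin{equation}\label{eq:quasi}
\|u-\widetilde u\|_{C^3(\overline D)}\lesssim\sigma^{-1}\big(\|\Delta\widetilde u\|_{C^{m}(\ov D)}+\|\partial_\nu\widetilde u-\lambda_*\widetilde u\|_{C^m(\partial D)}\big),\qquad m=m(d).
\end{equation}
Indeed, replace $\widetilde u$ by the Poisson integral of its boundary values, take the spectral projection, and use the spectral theorem and the Sobolev embedding. Each of these elliptic estimates is uniform for $D=D_h$ with $h$ bounded in $C^{m'}$, if $m'$ is large enough.

\subsection{Feller kernel}
As in \cite{BFR}, we let $\gamma_D(\xi,\xi')$ be the inward normal derivative of $P_D(\cdot,\xi')$ at $\xi\ne\xi'$. Then $\gamma_D(\xi,\xi')\approx|\xi-\xi'|^{-d}$, see \cite[Lemma 1]{BFR}, and
\begin{equation}\label{eq:feller}
\Lambda b(\xi)=-\int_{\partial D}\gamma_D(\xi,\xi')b(\xi')\,d\xi',\qquad \xi\notin\supp b.
\end{equation}
The Douglas formula \cite[Theorem 3]{BFR} with $p=2$, polarized, states that for smooth $\varphi$ and $g$,
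\begin{equation}\label{eq:douglas}
\langle\varphi,\Lambda g\rangle=\frac12\int_{\partial D}\int_{\partial D}(\varphi(\xi)-\varphi(\xi'))(g(\xi)-g(\xi'))\,\gamma_D(\xi,\xi')\,d\xi\,d\xi'.
\end{equation}
The $p$-forms of \cite{BFR} correspond to $\varphi=|g|^{p-1}\operatorname{sgn}g$.

\subsection{Measuring zero sets}
The next lemma is standard; compare B\"ar \cite{Bar}.
\begin{lemma}\label{lem:zero}
Let $Q\subset\mR^N$ be open and convex, of diameter at most $r$. Let $v\in C^\infty(Q)$, $j\le3$, and $|e_0|=1$. If $\partial_e^jv$ has no zeros in $Q$ for all unit vectors $e$ with $|e-e_0|\le1/10$, then $\cH^{N-1}(\{v=0\})\le C_Nr^{N-1}$.
\end{lemma}
\begin{proof}
The zero set is covered by the smooth hypersurfaces $\{\partial_{e_0}^iv=0,\ \partial_{e_0}^{i+1}v\ne0\}$, $0\le i<j$. Choose a basis $e_1,\dots,e_N$ of vectors as in the statement, such that every unit vector has scalar product at least $c_N>0$ in modulus with some $e_i$. By Rolle's theorem, each line parallel to $e_i$ contains at most $j$ zeros of $v$. We conclude by the area formula for the projections along $e_1,\dots,e_N$.
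\end{proof}

\section{The lower bound}\label{sec:lower}
We use \eqref{eq:douglas} at the endpoint $p=1$. It plays the role of the identities of Dong \cite{Dong} and Sogge and Zelditch \cite{SZ} for the Laplacian.
\begin{theorem}\label{th:lower}
Let $D\subset\mR^d$, $d\ge3$. If $\Lambda g=\lambda g$, $g\not\equiv0$, and $\lambda$ is large, then $\cH^{d-2}(Z(g))\gtrsim\lambda^{(4-d)/2}$.
\end{theorem}
\begin{proof}
Let $\varphi$ be smooth and $0\le\varphi\le1$. We split \eqref{eq:douglas} at $|\xi-\xi'|=r$, with $r$ small. Since $\gamma_D\lesssim|\xi-\xi'|^{-d}$, we get
\[
\lambda\langle\varphi,g\rangle\le Cr\|\nabla g\|_\infty\|\nabla\varphi\|_{L^1}+Cr^{-1}\|g\|_{L^1}.
\]
We may assume that $\cH^{d-2}(Z(g))<\infty$. Then the open set $\{g>0\}$ has perimeter $\lesssim\cH^{d-2}(Z(g))$, see \cite[Proposition 3.62]{AFP}. Thus we can let $\varphi\to\mathbf 1_{\{g>0\}}$ in $L^1$ with $\|\nabla\varphi\|_{L^1}\lesssim\cH^{d-2}(Z(g))$. As $g$ has mean zero, the left-hand side tends to $\lambda\|g\|_{L^1}/2$. Taking $r=4C/\lambda$, we obtain
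\[
\lambda^2\|g\|_{L^1}\lesssim\|\nabla g\|_\infty\,\cH^{d-2}(Z(g)).
\]
It remains to apply the estimate $\|\nabla g\|_\infty\lesssim\lambda^{d/2}\|g\|_{L^1(\partial D)}$ of Sogge, Wang, and Zhu \cite{SWZ}.
\end{proof}

\section{Construction of the eigenfunctions}\label{sec:constr}
Let $d\ge3$. We fix an admissible $h$, the domain $D=D_h$, and an integer $M$ larger than a constant depending only on $d$. The integer $k$ tends to infinity. Constants may depend on $D$, $M$, and the order of differentiation, but not on $k$. In contrast, the letter $A$ denotes various exponents \emph{which do not depend on $D$ or $M$}. We write $F=\cO(a)$ if $\|F\|_{C^m}\lesssim k^Aa$ for every $m$, with $A=A(d,m)$.

Let $\phi=\Re y^k=\rho^k\cos k\theta$. This function is harmonic, $\partial_\nu\phi=k\phi$ on $\partial D$ near $\Gamma$, and $\phi=\cO(e^{-ck})$ on $\overline D$ away from $\Gamma$. We fix a smooth cutoff $\zeta=\zeta(\rho,|z|)$, equal to $1$ near $\Gamma$ and supported in an open set where $D$ and $B$ coincide. We also fix a nonzero smooth radial function $\chi\ge0$ on $\mR^{d-2}$, supported in $\{1\le|z|\le2\}$. On $S$ we define
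\[
\chi_k=\chi(\sqrt k\,z),\qquad b=\chi_k\rho^k,\qquad \Sigma=\{\xi\in S:|z|\le2k^{-1/2}\}.
\]
Note that $\Sigma\subset\partial D$ and $\rho^k\approx1$ on $\Sigma$. In the next three lemmas $\lambda$ is any number with $|\lambda-k|\le1/k$.

\subsection{Low frequencies}
Let $\wt(x)=(1+\sqrt k\dist(x,\Gamma))^{1-d}$. We call $F\in C^\infty(\partial D)$ \emph{slow} if $|\nabla^jF|\lesssim k^{j/2}\wt$ for all $j\ge0$. For instance, $b$ is slow. We put
\[
\mathcal RF=P_D\Big[\sum_{0\le j<6M}\lambda^{-j}\Lambda^jF\Big].
\]

\begin{lemma}\label{lem:slow}
If $F$ is slow, then on $\overline D$,
\begin{equation}\label{eq:slow}
|P_D[F]|\lesssim(1+\sqrt k\,\delta_D)\wt,\qquad|\nabla^jP_D[F]|\lesssim k^{j/2}\wt,\quad j\ge1.
\end{equation}
Consequently, $k^{-1/2}\Lambda F$ is slow, $\mathcal RF=\cO(1)$, and $(\partial_\nu-\lambda)\mathcal RF=-\lambda F+\cO(k^{-3M})$.
\end{lemma}
\begin{proof}
Let $r=k^{-1/2}$ and $\ell=r+\dist(\cdot,\Gamma)$, so that $\wt=(r/\ell)^{d-1}$. We claim that
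\begin{equation}\label{eq:conv}
\int_{\partial D}(r+|x-\xi|)^{-d}\,\wt(\xi)\,d\xi\lesssim r^{-1}\wt(x),\qquad x\in\overline D.
\end{equation}
This is clear for the part where $\ell(\xi)\ge\ell(x)/2$. On the rest, $|x-\xi|\ge\ell(x)/2$. Integrating there first in $\theta$, we get the bound $\ell(x)^{1-d}\int_{\mR^{d-2}}(1+|z|/r)^{1-d}dz\approx r^{-1}\wt(x)$.

Now split $F$ by a smooth cutoff equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$. By the maximum principle and rescaled Schauder estimates, the $j$-th derivatives at $x$ of the Poisson integral of the near part are $O(r^{-j}\wt(x))$ for $j\ge0$. The far part is estimated by \eqref{eq:P} and \eqref{eq:conv}. This proves \eqref{eq:slow}. The last assertion holds because $(\partial_\nu-\lambda)\mathcal RF=-\lambda F+\lambda^{1-6M}\Lambda^{6M}F$.
\end{proof}

The following lemma describes the function which will dominate away from $\Gamma$.

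\begin{lemma}\label{lem:tail}
Let $W=\mathcal R(b+k^{-1}F_1)$, where $F_1$ is slow. There is a constant $C_0$ such that:
\begin{enumerate}
\item[(a)] $|\nabla^jW|\lesssim k^{j/2}\wt$ on $\overline D$ for $j\ge1$;
\item[(b)] $W\ge k^{-1/2}\wt$ where $\delta_D\ge C_0/k$;
\item[(c)] if $\xi\in\partial D\setminus\Sigma$, then $a(\xi):=\int\gamma_D(\xi,\xi')b(\xi')\,d\xi'\gtrsim\sqrt k\,\wt(\xi)$, and for $x=\xi+s\vec n$ with $0\le s\le 2C_0/k$,
\[
W(x)=a(\xi)\big(s-1/k+O(k^{-3/2})\big),\qquad\nabla W(x)=a(\xi)\big(\vec n+O(k^{-1/2})\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:slow}, there are slow functions $G$ and $G'$ such that
\[
W=P_D[b]+k^{-1}P_D[\Lambda b]+k^{-1}P_D[G]=P_D[b]+k^{-1/2}P_D[G'].
\]
This gives (a). With $r$ and $\ell$ as above, $b\approx1$ on a subset of $\partial D\cap B(x,4\ell(x))$ of measure $\gtrsim\ell(x)r^{d-2}$. Hence $\int|x-\xi|^{-d}b(\xi)\,d\xi\gtrsim\sqrt k\,\wt(x)$. This yields the bound for $a$, and by \eqref{eq:P} and \eqref{eq:slow},
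\[
W\ge c\sqrt k\,\delta_D\wt-C(k^{-1/2}+\delta_D)\wt,
\]
which implies (b). For $\xi\notin\Sigma$, formula \eqref{eq:feller} gives $W(\xi)=-a/k+O(\wt/k)$ and $\nabla W(\xi)=a\vec n+O(\wt)$. Since $|\nabla^2W|\lesssim k\wt$, (c) follows from Taylor's formula.
\end{proof}

\subsection{High frequencies}
We call $G\in C^\infty(S)$ \emph{fast} if it is even, supported in $\Sigma$, and has only frequencies $\ge k$. Then we let $\mu(G)=\int_SG\phi/\int_S\phi^2$. Note that $\mu(G)=0$ if all the frequencies exceed $k$.

\begin{lemma}\label{lem:fast}
Let $G=\cO(1)$ be fast. There is an even harmonic function $v=\cO(1)$ on $\overline B$, having only frequencies of $G$, such that $(\partial_\nu-\lambda)v=G-\mu(G)\phi$ on $S$, and
\begin{equation}\label{eq:fast}
|\nabla^jv|\lesssim k^A(k^{M/2}\rho^k+k^{-3M/2}),\qquad 0\le j\le3 .
\end{equation}
Moreover, $\Delta(\zeta v)$ on $\overline D$ and $(\partial_\nu-\lambda)(\zeta v)-G+\mu(G)\phi$ on $\partial D$ are $\cO(e^{-ck})$, and
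\begin{equation}\label{eq:dual}
|\langle G-\mu(G)\phi,f\rangle|\lesssim k^A\big(\|(\Lambda-\lambda)f\|+e^{-ck}\|f\|\big),\qquad f\in C^\infty(\partial D).
\end{equation}
\end{lemma}
\begin{proof}
The coefficient of $e^{in\theta}$ in $G$ is bounded by $Ck^An^{-2}\rho^k$. The corresponding coefficient of $P_B[G]$ is annihilated by $\Delta-n^2/\rho^2$ and vanishes for $\rho=0$. For $|n|\ge k$ the function $\rho^k$ is a supersolution of this equation. By the maximum principle, $U=P_B[G]-\mu(G)\phi$ satisfies $|U|\lesssim k^A\rho^k$.

Up to a factor, $\phi$ is the only even harmonic polynomial of degree at most $k$ with frequencies $\ge k$. Therefore $U=\sum_{l>k}Y_l$, with $Y_l$ harmonic and homogeneous of degree $l$. Let
\[
v(x)=\sum_{l>k}\frac{Y_l(x)}{l-\lambda}=\int_0^1\tau^{-\lambda-1}U(\tau x)\,d\tau.
\]
Then $v=\cO(1)$ and $v$ satisfies the boundary condition. For $\tau\le1/2$ the expansion gives $|U(\tau x)|\lesssim k^A\tau^{k+1}$. Splitting the integral at $\tau=2^{-k}$, we get $|v|\lesssim k^A(\rho^k+2^{-k})$. For $j\le3$ and $0<s\le1/k$ we have the interpolation inequality
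\[
|\nabla^jv(x)|\lesssim s^{-3}\sup_{B(x,s)\cap B}|v|+s^9\|v\|_{C^{12}}.
\]
Taking $s=k^{-M/6}$ gives \eqref{eq:fast}. Interpolation also shows that $v=\cO(e^{-ck})$ away from $\Gamma$, which yields the statements on $\zeta v$. Green's identity for $\zeta v$ and $P_D[f]$ now gives \eqref{eq:dual}.
\end{proof}

\subsection{The perturbed domain}
Let
\[
\eta_1=\chi_k\cos2k\theta,\qquad\eta_2=\chi_k\cos k\theta,\qquad\eta=\alpha\eta_1+\beta\eta_2,
\]
where $\beta=k^{-3M/2}$, and $\alpha\in[k^{-M},2k^{-M}]$ is chosen below. The term $\eta_2$ will produce $b$, and $\eta_1$ will isolate the eigenvalue. We consider \emph{any} domain $D'=D_{h'}$ with $h'$ smooth and even, and
\begin{equation}\label{eq:robust}
\|h'-h-\eta\|_{C^{m_0}}\le k^{-3M}.
\end{equation}
Only a number of derivatives depending on $d$ will be used on $D'$. We fix $m_0=m_0(d)$ so large that the corresponding elliptic estimates are uniform, and for quantities involving $D'$ the symbol $\cO$ refers to these finitely many norms. Functions on $\overline D$ are extended to $\mR^d$ by a linear operator preserving the $C^m$ bounds and evenness.

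We use the coordinates $x=e^t\xi$, $\xi\in S$. In this subsection $\nabla$ and $\dv$ act in $\xi$. On the surface $t=\eta(\xi)$ the normal derivative is $e^{-\eta}(1+|\nabla\eta|^2)^{-1/2}(\partial_t-\nabla\eta\cdot\nabla)$. Let $U=\cO(1)$ be harmonic in $D$ near $\Sigma$, so that $\partial_t^2U+(d-2)\partial_tU+\dv\nabla U=0$ there. If $\lambda'=k+O(k^{A-M})$, then Taylor's formula shows that $\partial_\nu U-\lambda'U$ on $\partial D'$, pulled back radially to $\partial D$, equals
\begin{equation}\label{eq:taylor}
(\partial_\nu-\lambda')U+L(\eta,U)+(k-\lambda')\eta\,\partial_tU+Q(\eta,\eta,U)+\cO(k^{-3M}).
\end{equation}
Here $Q$ is symmetric and bilinear in its first two arguments, and, at $t=0$,
\begin{align*}
L(\eta,U)&=-\dv(\eta\nabla U)-(k+d-1)\eta\,\partial_tU,\\
Q(\eta,\eta,U)&=\tfrac12\eta^2\big((\partial_t-1)^2\partial_t-k\partial_t^2\big)U-\tfrac12|\nabla\eta|^2\partial_tU-\eta\nabla\eta\cdot\nabla(\partial_t-1)U.
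\end{align*}
Both expressions are supported in $\Sigma$ and are equivariant under rotations in $\theta$.

The function $L(\eta_1,\phi)$ is fast, with frequencies $k$ and $3k$. Let $\mu_1=\mu(L(\eta_1,\phi))$. Since $|\nabla\phi|^2=k^2\rho^{2k-2}-k^2\phi^2$ on $S$, integration by parts gives
\[
\mu_1=-\Big(k^2+\frac{d-1}2k\Big)\frac{\int_S\chi_k\rho^{2k}}{\int_S\rho^{2k}},\qquad\text{so}\quad|\mu_1|\approx k^2.
\]
As $\alpha$ varies, $k+\alpha\mu_1$ fills an interval of length $\approx k^{2-M}$. The operator $\Lambda$ of $D$ has $O(k^{d-1})$ eigenvalues below $2k$. Therefore we can fix $\alpha$ so that
\begin{equation}\label{eq:gap}
\lambda:=k+\alpha\mu_1\quad\text{satisfies}\quad\dist(\lambda,\operatorname{spec}\Lambda)\ge k\sigma,\qquad\text{where }\sigma:=k^{-M-d-1}.
\end{equation}

\begin{lemma}\label{lem:gap}
The space spanned by the even eigenfunctions of $D'$ with eigenvalues in $[\lambda-\sigma,\lambda+\sigma]$ has dimension at most one.
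\end{lemma}
\begin{proof}
Suppose not. Then this space contains $\psi$ with $\|\psi\|_{L^2(\partial D')}=1$ such that the restriction $f$ of its extension to $\partial D$ satisfies $\langle f,\phi\rangle=0$. We have $\psi=\cO(1)$. Since $\Delta\psi=0$ on $D'$, we have $\Delta\psi=\cO(k^{-2M})$ on $D$, hence $\psi-P_D[f]=\cO(k^{-2M})$. Also, $\|f\|=1+o(1)$. As $k^A\beta=o(\sigma)$, \eqref{eq:taylor} yields
\[
\|(\Lambda-\lambda)f+\alpha L(\eta_1,P_D[f])\|\le2\sigma.
\]
In particular $\|(\Lambda-\lambda)f\|\lesssim k^{A-M}$, so we may replace $\partial_tP_D[f]$ by $kf$ in $L$. We get
\begin{equation}\label{eq:approx}
\|(\Lambda-\lambda)f+\alpha\mathcal Lf\|\le3\sigma,\qquad\text{where }\mathcal Lf=-\dv(\eta_1\nabla f)-k(k+d-1)\eta_1f.
\end{equation}
Let $\Pi$ be the spectral projection of $\Lambda$ for $[\lambda-k^{-M/2},\lambda+k^{-M/2}]$. Then $\|f-\Pi f\|\lesssim k^{A-M/2}$, so $\|\Pi f\|\ge1/2$. Let $f'$ be an even unit vector in the range of $\Pi$; note that $f'=\cO(1)$. Near $\Gamma$ we denote by the superscripts $<$ and $\ge$ the parts with frequencies $<k$ and $\ge k$. By the symmetry of $\mathcal L$,
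\[
\langle\mathcal Lf,f'\rangle=\langle\mathcal L(f^<),f'\rangle+\langle f,(\mathcal Lf')^\ge\rangle.
\]
Since $\eta_1$ has frequency $2k$, the function $\mathcal L(f^<)$ is fast with frequencies $>k$. By \eqref{eq:dual}, the first term is $O(k^{A-M/2})$. The function $(\mathcal Lf')^\ge$ is fast and $\langle f,\phi\rangle=0$, so by \eqref{eq:dual} the second term is $O(k^{A-M})$. Thus $\alpha\|\Pi\mathcal Lf\|\le\sigma$, and \eqref{eq:approx} gives $\|(\Lambda-\lambda)\Pi f\|\le4\sigma$. This contradicts \eqref{eq:gap}.
\end{proof}

\begin{proposition}\label{prop:mode}
There is $W$ as in Lemma~\ref{lem:tail} such that, for large $k$, every $D'$ satisfying \eqref{eq:robust} has a Steklov eigenfunction $u$ with eigenvalue $k+o(1)$ and
\begin{equation}\label{eq:mode}
|\nabla^j(u-\phi+\varepsilon W)|\le k^{-1}(\rho^k+\varepsilon\wt)\quad\text{on }\overline{D'},\qquad 0\le j\le3.
\end{equation}
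Here $\varepsilon=\beta k^2/(2\lambda)$, and $\nabla$ is the full gradient.
\end{proposition}
\begin{proof}
We look for an approximate eigenfunction and eigenvalue of the form
\[
\widetilde u=\phi+\alpha u_1+\beta u_2+\alpha^2u_3+\alpha\beta u_4,\qquad\lambda_*=\lambda+\alpha^2\mu_2 ,
\]
with $u_i=\cO(1)$ even and $\Delta u_i=\cO(e^{-ck})$ on $\overline D$. Note that $\alpha^3\approx\beta^2=k^{-3M}$, and that $(\partial_\nu-\lambda)\phi=-\alpha\mu_1\phi+\cO(e^{-ck})$ on $\partial D$. By \eqref{eq:taylor}, we will have $\partial_\nu\widetilde u-\lambda_*\widetilde u=\cO(k^{-3M})$ on $\partial D'$ if the following equations hold on $\partial D$ up to $\cO(k^{-3M})$:
\begin{align*}
(\partial_\nu-\lambda)u_1&=\mu_1\phi-L(\eta_1,\phi),\\
(\partial_\nu-\lambda)u_2&=-L(\eta_2,\phi),\\
(\partial_\nu-\lambda)u_3&=\mu_2\phi-R_3,& R_3&=L(\eta_1,u_1)+Q(\eta_1,\eta_1,\phi)-\mu_1k\eta_1\phi,\\
(\partial_\nu-\lambda)u_4&=-R_4,& R_4&=L(\eta_1,u_2)+L(\eta_2,u_1)+2Q(\eta_1,\eta_2,\phi)-\mu_1k\eta_2\phi.
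\end{align*}

Lemma~\ref{lem:fast} gives $u_1=\zeta v_1$, with frequencies $k$ and $3k$. Then $R_3$ is fast, with frequencies $k$, $3k$, $5k$, and the same lemma gives $u_3$ and $\mu_2=\mu(R_3)=O(k^A)$. The function $-L(\eta_2,\phi)$ has frequencies $0$ and $2k$. Its part of frequency $0$ is
\[
\tfrac12\big(\dv(\chi_k\nabla\rho^k)+k(k+d-1)b\big)=\tfrac12k^2(b+k^{-1}F_1),
\]
where $F_1$ is slow. We take $W=\mathcal R(b+k^{-1}F_1)$ and $u_2=\zeta v_2-k^2W/(2\lambda)$, where $v_2$ is given by Lemma~\ref{lem:fast} for the part of frequency $2k$.

To find $u_4$, we first consider the term $L(\eta_1,W)$ in $R_4$. It is a sum of $e^{\pm2ik\theta}$ times amplitudes whose $j$-th derivatives are $O(k^{2+j/2})$. Integration by parts in $\theta$ shows that its part with frequencies $\le k$ is $\cO(k^{-3M})$. The remaining part is fast, with frequencies $>k$. The other terms of $R_4$ have frequencies $0$, $2k$, $4k$; let $F_2$ be their part of frequency $0$. By Lemmas~\ref{lem:slow} and~\ref{lem:fast}, $u_4$ exists provided that $k^{-A}F_2$ is slow for some $A=A(d)$.

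To verify this, let $\mathcal X$ be the set of the rotation fields $x_i\partial_j-x_j\partial_i$, $i<j$, other than $\partial_\theta$. Call $G\in C^\infty(S)$ \emph{tame} if for some $A=A(d)$, all $j$, and all $X_1,\dots,X_j\in\mathcal X$,
\[
\|X_1\cdots X_jG\|_{L^2(S)}\lesssim k^{A+j/2}.
\]
Near $\Gamma$ each $X\in\mathcal X$ is a combination of $\partial_{z_i}$ and $z_i\partial_\theta$ with smooth coefficients. Hence $\eta_1$, $\eta_2$, and $\phi=(1-|z|^2)^{k/2}\cos k\theta$ are tame. Since $\partial_\theta$ is a commutator of two elements of $\mathcal X$, all rotation fields preserve tameness. By the Sobolev embedding we may replace $L^2$ by $L^\infty$ in the definition. Thus $GG'$, $\nabla G\cdot\nabla G'$, and $\dv\nabla G$ are tame for tame $G,G'$. The Dirichlet-to-Neumann operator of $B$ and the multiplier $1/(l-\lambda)$, $l>k$, commute with rotations, so they preserve tameness. So do the projections onto a given frequency, because rotations in $\theta$ preserve the span of $\mathcal X$. It follows that $v_1$, $v_2$, their $t$-derivatives on $S$, and $F_2$ are tame. Now $F_2$ does not depend on $\theta$, so $(\dv\nabla)^jF_2=(\sum_{X\in\mathcal X}X^2)^jF_2$. Hence $\|F_2\|_{H^{2j}}\lesssim k^{A+j}$ for all $j$. As $F_2$ is supported in $\Sigma$, the Sobolev embedding shows that $k^{-A}F_2$ is slow for a larger $A$.

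Every point of $D'$ lies within $O(k^{-M})$ of $\overline D$, so $\Delta\widetilde u=\cO(k^{-3M})$ on $D'$ by Taylor's formula. By \eqref{eq:quasi} and Lemma~\ref{lem:gap}, $D'$ has a solution $u$ of the Steklov equations with eigenvalue in $[\lambda-\sigma,\lambda+\sigma]$ such that $\|u-\widetilde u\|_{C^3}\lesssim k^{A-2M}$. Together with \eqref{eq:fast} for $v_1$ and $v_2$, this gives
\[
|\nabla^j(u-\phi+\varepsilon W)|\lesssim k^A(k^{-M/2}\rho^k+k^{-2M})\quad\text{on }\overline{D'},\qquad 0\le j\le3.
\]
Since $\varepsilon\wt\gtrsim k^{-3M/2-d}$ and $M$ is large, \eqref{eq:mode} follows. In particular, $u\not\equiv0$.
\end{proof}

\section{The nodal sets}\label{sec:nodal}
We keep the setting of Section~\ref{sec:constr}.
\begin{proposition}\label{prop:nodal}
Let $u$ be as in Proposition~\ref{prop:mode} and $g=u|_{\partial D'}$. Uniformly in $D'$,
\[
\cH^{d-1}(Z(u))\le\cH^{d-1}(\partial D)+o(1),\qquad\cH^{d-2}(Z(g))\lesssim k^{\frac{4-d}2}(\log k)^{\frac{d-2}2},
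\]
and $\dist(\cdot,\Gamma)\lesssim(\log k/k)^{1/2}$ on $Z(g)$.
\end{proposition}
\begin{proof}
By Taylor's formula, (a) and (c) of Lemma~\ref{lem:tail} remain true within $O(k^{-M})$ of $\overline D$, in particular on $\overline{D'}$. Let
\[
T=\{x\in\overline{D'}:\ \rho^k\ge k^{-3/4}\varepsilon\wt\}.
\]
On $T$ we have $1-\rho\lesssim\log k/k$, and so $|z|^2\lesssim\log k/k$. Over distances $O(1/k)$, the weight $\wt$ changes by a bounded factor, and so does $\rho^k$ if $\rho\ge1/2$. Hence the estimates below, on $T$ and off $T$, extend to the $1/k$-neighborhoods of these sets.

We first consider $x\in\overline{D'}\setminus T$. By \eqref{eq:mode},
\[
|u+\varepsilon W|\lesssim k^{-3/4}\varepsilon\wt,\qquad|\nabla(u+\varepsilon W)|\lesssim k^{1/4}\varepsilon\wt .
\]
Let $s$ be the signed distance from $x$ to $\partial D$, positive in $D$. If $s\ge C_0/k$, then $u(x)<0$ by (b). Otherwise $x=\xi+s\vec n$, where $\xi\notin\Sigma$ because $x\notin T$. By (c),
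\begin{equation}\label{eq:outside}
u(x)=-\varepsilon a(\xi)\big(s-1/k+O(k^{-5/4})\big),\qquad\nabla u(x)=-\varepsilon a(\xi)\big(\vec n+O(k^{-1/4})\big).
\end{equation}
On $\partial D'$ we have $s=O(k^{-M})$, so $g>0$ on $\partial D'\setminus T$. This proves the last assertion. By \eqref{eq:outside}, $Z(u)\setminus T$ lies on a smooth hypersurface with normal $\vec n+o(1)$ at distance $(1+o(1))/k$ from $\partial D$, and it meets each normal segment at most once. Its measure is therefore at most $\cH^{d-1}(\partial D)+o(1)$.

Next we consider $T$. By \eqref{eq:mode} and (a),
\begin{equation}\label{eq:inside}
|\nabla^j(u-\phi)|\lesssim k^{3/4+j/2}\rho^k,\qquad j=1,2,3,
\end{equation}
which is $o(k^j\rho^k)$ for $j=2,3$. For $e=(e_y,e_z)$ we have $\partial_e^2\phi=k(k-1)\Re(y^{k-2}e_y^2)$. Take a ball of radius $1/(10k)$ meeting $T$, and a unit vector $e_0$ in the $y$-plane for which $y^{k-2}e_0^2>0$ at the center. Then $\partial_e^2u\gtrsim k^2\rho^k$ on the intersection of the ball with $D'$, whenever $|e-e_0|\le1/10$. This intersection is convex, so by Lemma~\ref{lem:zero} it contains a part of $Z(u)$ of measure $O(k^{1-d})$. The set $T$ is covered by $O(k\cdot\log k\cdot(k\log k)^{(d-2)/2})$ such balls. Therefore
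\[
\cH^{d-1}(Z(u)\cap T)\lesssim k^{\frac{2-d}2}(\log k)^{\frac d2}=o(1).
\]

Finally, we parametrize $\partial D'$ near $\Gamma$ by the coordinates $(\theta,z)$ of the radial projection to $S$. There $h'=\cO(k^{-M})$. On $T$, each $z$-derivative of $(1-|z|^2)^{k/2}$ costs a factor $o(k)$. By \eqref{eq:inside}, for unit vectors $e=(e_\theta,e_z)$ in these coordinates,
\[
\partial_e^2g=-k^2\rho^k\big(e_\theta^2\cos k\theta+o(1)\big),\qquad\partial_e^3g=k^3\rho^k\big(e_\theta^3\sin k\theta+o(1)\big).
\]
On each coordinate ball of radius $1/(10k)$, one of $|\cos k\theta|$ and $|\sin k\theta|$ is at least $1/2$ throughout. Lemma~\ref{lem:zero} bounds the measure of $Z(g)$ in such a ball by $O(k^{2-d})$. As $O(k(k\log k)^{(d-2)/2})$ balls cover $T\cap\partial D'$, the proof is complete.
\end{proof}

\begin{theorem}\label{th:main}
Let $d\ge3$ and let $\omega\colon(0,\infty)\to(0,\infty)$ tend to infinity at infinity. There is a smooth strictly convex domain $D\subset\mR^d$, arbitrarily close to $B$ in the $C^\infty$ topology, with Steklov eigenfunctions $u_j$ and eigenvalues $\lambda_j\to\infty$ such that, for $g_j=u_j|_{\partial D}$,
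\[
\limsup_{j\to\infty}\cH^{d-1}(Z(u_j))\le\cH^{d-1}(\partial D),\qquad
\cH^{d-2}(Z(g_j))\le\omega(\lambda_j)\,\lambda_j^{\frac{4-d}2}(\log\lambda_j)^{\frac{d-2}2}.
\]
Furthermore, $Z(g_j)$ lies within distance $\omega(\lambda_j)(\log\lambda_j/\lambda_j)^{1/2}$ of $\Gamma$.
\end{theorem}
\begin{proof}
Fix $m\ge m_0$ and $0<\epsilon_1<\kappa/2$, and let $h_0=0$. Suppose that an admissible $h_{j-1}$ and $\epsilon_j>0$ are given. We apply the construction to $h_{j-1}$ with a large $M=M_j>m+j$. Since $\|\eta\|_{C^{m+j}}\lesssim k^{m+j-M_j}$, we can take $k=k_j>j$ so large that $\|\eta\|_{C^{m+j}}\le\epsilon_j$. We also require that Proposition~\ref{prop:nodal} holds with $o(1)\le1/j$ and with constants at most $\frac12\inf_{s\ge k_j-1}\omega(s)$. Let
\[
h_j=h_{j-1}+\eta,\qquad\epsilon_{j+1}=\tfrac12\min(\epsilon_j,k_j^{-3M_j}).
\]
The function $h_j$ is admissible, because $\eta$ vanishes near $\Gamma$ and $\sum_i\epsilon_i\le2\epsilon_1<\kappa$.

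The sequence $h_j$ converges in $C^\infty$ to an even function $h$, with $\|h\|_{C^m}\le2\epsilon_1$ and $\|h-h_j\|_{C^{m_0}}\le k_j^{-3M_j}$. Thus $D=D_h$ satisfies \eqref{eq:robust} at every step $j$. Since $\cH^{d-1}(\partial D_{h_j})\to\cH^{d-1}(\partial D)$, Proposition~\ref{prop:nodal} gives the result.
\end{proof}

\section{The planar case}\label{sec:plane}
We use the following theorem of Rozenblyum \cite{Roz}, see also \cite{GP}. If $D\subset\mR^2$ is smooth and simply connected, with perimeter $2\pi\ell$, and $0=\lambda_0<\lambda_1\le\dots$ are its Steklov eigenvalues, then $\lambda_{2k-1}$ and $\lambda_{2k}$ are both $k/\ell+O(k^{-N})$ for every $N$. The expansion below is related to the boundary localization found by Hislop and Lutzer \cite{HL}.

\begin{theorem}\label{th:plane}
For every smooth simply connected domain $D\subset\mR^2$ we have $\cH^1(Z(u))/\log\lambda\to\infty$ as $\lambda\to\infty$. On the other hand, for every $\omega(\lambda)\to\infty$ there is a smooth strictly convex domain with eigenfunctions $u_j$ and eigenvalues $\lambda_j\to\infty$ such that
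\[
\cH^1(Z(u_j))\le\omega(\lambda_j)\log\lambda_j.
\]
\end{theorem}
\begin{proof}
For the first statement we may assume that $\ell=1$. Let $s$ be the arc length. Extend $e^{is}$ to a smooth function $w$ near $\partial D$ with $\bar\partial w$ vanishing to infinite order on $\partial D$. Then $w$ maps a collar diffeomorphically onto an annulus, $1-|w|\approx\delta_D$, and $\partial_\nu w^k=kw^k$ on $\partial D$. If $\zeta$ is a cutoff to the collar, then $\Delta(\zeta w^k)=O(k^{-N})$ in every $C^m$, for all $N$. By Rozenblyum's theorem and the spectral theorem, each eigenfunction with eigenvalue near $k$ is a multiple of $\zeta\Re(e^{i\vartheta}w^k)+O(k^{-N})$, uniformly on $D$, for some real $\vartheta$. So for fixed $N$ and large $k$ it has at least $2k$ zeros on every curve $|w|=r$ with $k^{-N}\le r^k<1$. These values of $r$ fill an interval of length $\approx N\log k/k$. The coarea inequality gives $\cH^1(Z(u))\ge cN\log k$, where $c$ does not depend on $N$.

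For the second statement, let $h$ be a real even function on the unit circle, small in $C^2$. Let $\Phi_h$ be the holomorphic function on the disk $B$ with $\Phi_h(0)=0$, $\Phi_h'(0)>0$, $\Phi'_h\neq 0$, and $|\Phi_h'|=e^h$ on the circle. It maps $B$ onto a strictly convex domain, changes lengths by bounded factors, and turns the Steklov condition into $\partial_ru=\lambda e^hu$.

Assume that $h$ is real-analytic. Let $2\pi\ell=\int_0^{2\pi}e^h$ and $s(\theta)=\ell^{-1}\int_0^\theta e^h$. Now $w=e^{is}$ extends conformally to an annulus, and $\partial_rw^k=(k/\ell)e^hw^k$ on the circle. Let $\zeta$ be a radial cutoff to the annulus. The functions $\zeta\Re w^k$ and $\zeta\operatorname{Im}w^k$ are an even and an odd approximate eigenfunction. Hence, by Rozenblyum's theorem, the large even eigenvalues are simple and equal to $k/\ell+o(1)$.

Let $M$ be large, $\beta=k^{-M}$, and $\eta=\log(1+\beta\cos ks)$. Let $h'$ be smooth and even, with $\|h'-h-\eta\|_{C^{m_0}}\le\beta^2$. By the min-max principle, replacing $h$ by $h'$ changes each even eigenvalue by a factor $1+O(\beta)$. So exactly one even eigenvalue for $h'$ lies within $1/(2\ell)$ of $k/\ell$. Let
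\[
\widetilde u=\zeta\Re\big(w^k+\tfrac12\beta w^{2k}\big)-\tfrac12\beta .
\]
Its Laplacian is exponentially small. On the circle,
\[
\partial_r\widetilde u=\frac k\ell e^h(\cos ks+\beta\cos2ks)=\frac k\ell e^{h'}\widetilde u+\cO(\beta^2).
\]
By \eqref{eq:quasi}, there is an eigenfunction $u$ for $h'$ with eigenvalue $k/\ell+O(1)$ and $\|u-\widetilde u\|_{C^3}\lesssim k^A\beta^2$. We have $u<0$ outside the collar $\{|w|^k\ge\beta/4\}$. In the coordinate $w$, this collar is covered by $O(k\log k)$ disks of radius $1/(10k)$. On each of them the second derivatives of $u-\Re w^k$ are $o(k^2|w|^k)$. As in Proposition~\ref{prop:nodal}, Lemma~\ref{lem:zero} yields $\cH^1(Z(u))\lesssim\log k$, with a constant depending only on $h$ and $M$.

Since $h+\eta$ is again even and real-analytic, the iteration from the proof of Theorem~\ref{th:main} applies and gives the required domain.
\end{proof}

\begin{thebibliography}{99}
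\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.
\bibitem{Arn} V. I. Arnol'd. Modes and quasimodes. \emph{Funct. Anal. Appl.}, 6:94--101, 1972.
\bibitem{Bar} C. B\"ar. Zero sets of solutions to semilinear elliptic systems of first order. \emph{Invent. Math.}, 138:183--202, 1999.
\bibitem{BL} K. Bellov\'a and F.-H. Lin. Nodal sets of Steklov eigenfunctions. \emph{Calc. Var. Partial Differential Equations}, 54:2239--2268, 2015.
\bibitem{BFR} K. Bogdan, D. Fafu{\l}a, and A. Rutkowski. The Douglas formula in $L^p$. \emph{NoDEA Nonlinear Differential Equations Appl.}, 30, 2023.
\bibitem{BG} O. P. Bruno and J. Galkowski. Domains without dense Steklov nodal sets. \emph{J. Fourier Anal. Appl.}, 26, 2020.
\bibitem{Dec} S. Decio. Hausdorff measure bounds for nodal sets of Steklov eigenfunctions. \emph{Anal. PDE}, 17:1237--1259, 2024.
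\bibitem{Dong} R.-T. Dong. Nodal sets of eigenfunctions on Riemann surfaces. \emph{J. Differential Geom.}, 36:493--506, 1992.
\bibitem{GP} A. Girouard and I. Polterovich. Spectral geometry of the Steklov problem. \emph{J. Spectr. Theory}, 7:321--359, 2017.
\bibitem{HL} P. D. Hislop and C. V. Lutzer. Spectral asymptotics of the Dirichlet-to-Neumann map on multiply connected domains in $\mR^d$. \emph{Inverse Problems}, 17:1717--1741, 2001.
\bibitem{Log} A. Logunov. Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture. \emph{Ann. of Math.}, 187:241--262, 2018.
\bibitem{PST} I. Polterovich, D. A. Sher, and J. A. Toth. Nodal length of Steklov eigenfunctions on real-analytic Riemannian surfaces. \emph{J. Reine Angew. Math.}, 754:17--47, 2019.
\bibitem{Roz} G. V. Rozenblyum. On the asymptotics of the eigenvalues of certain two-dimensional spectral problems. \emph{Selecta Math. Soviet.}, 5:233--244, 1986.
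\bibitem{SWZ} C. D. Sogge, X. Wang, and J. Zhu. Lower bounds for interior nodal sets of Steklov eigenfunctions. \emph{Proc. Amer. Math. Soc.}, 144:4715--4722, 2016.
\bibitem{SZ} C. D. Sogge and S. Zelditch. Lower bounds on the Hausdorff measure of nodal sets. \emph{Math. Res. Lett.}, 18:25--37, 2011.
\bibitem{WZ} X. Wang and J. Zhu. A lower bound for the nodal sets of Steklov eigenfunctions. \emph{Math. Res. Lett.}, 22:1243--1253, 2015.
\bibitem{Zel} S. Zelditch. Hausdorff measure of nodal sets of analytic Steklov eigenfunctions. \emph{Math. Res. Lett.}, 22:1821--1842, 2015.
\bibitem{Zhu} J. Zhu. Geometry and interior nodal sets of Steklov eigenfunctions. \emph{Calc. Var. Partial Differential Equations}, 59, 2020.
\end{thebibliography}
\end{document}
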